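\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\EE}{\mathbb{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Partial index and the exponentially large localization length\\ in graphene with smooth disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the tight-binding Hamiltonian of graphene with a random scalar potential whose correlation length $\xi$ is large compared with the bond length. For an analytic impurity profile, we prove that the localization length is at least $e^{c\xi}$ at all energies that the potential cannot shift to the van Hove singularities. An exponential bound is what the scaling theory of localization predicts in two dimensions; to our knowledge, only power bounds had been proved for two-dimensional random Schr\"odinger operators with time-reversal symmetry. For a band-limited profile and a small coupling constant~$\lambda$, the bound becomes $\lambda^{-c\xi}$. The proof develops the partial spectral flow of Katsnelson and Nazaikinskii. If the states were localized, then one valley would have a half-integer index, and rotating a large disk of impurities through~$\pi$ would have to both preserve this index and reverse its sign.

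\medskip\noindent
\textbf{Keywords:} Anderson localization $\cdot$ Graphene $\cdot$ Partial spectral flow $\cdot$ Valley index $\cdot$ Quantum transport
\end{abstract}

\section{Introduction}

Dimension two is the borderline case in the theory of disordered conductors. According to the scaling theory~\cite{AALR,LR}, a spinless particle in a random potential on the plane is always localized, but its localization length is exponentially large in $k_Fl$, where $k_F$ is the Fermi wave number and $l$ is the mean free path. Rigorous lower bounds are much weaker. For the Anderson model with a small coupling constant~$\lambda$, Schlag, Shubin, and Wolff~\cite{SSW} obtained the bound $\lambda^{-2+\epsilon}$, and the work on quantum diffusion~\cite{Her,BDH} goes beyond the kinetic scale $\lambda^{-2}$ by a small power of~$\lambda$. For two-dimensional random band matrices, every power of the band width has been reached~\cite{DYYY}. Topological arguments have no such limitation on the scale~\cite{BES,GKS}, but they rely on a nonzero Hall conductance, which time-reversal symmetry forbids. We know of no proof of an exponential lower bound for a real two-dimensional random Schr\"odinger operator.

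The question is especially natural for graphene. A slowly varying potential hardly scatters electrons between the valleys $K$ and~$K'$, and there are strong physical arguments that a single Dirac cone cannot be localized. They are based on the sigma model with a topological term~\cite{OGM}, on numerical scaling~\cite{BTBB}, and on a $\mathbb{Z}_2$ spectral flow~\cite{NKR}. Thus, one expects graphene with long-range disorder to conduct up to very large distances, beyond which intervalley scattering restores localization~\cite{AE}.

These arguments do not apply directly to the honeycomb lattice. Its Hall conductance is zero, the valley is not a conserved quantum number, and the antiunitary symmetry of the Dirac operator used in~\cite{NKR} is broken by trigonal warping. Moreover, the error of the Dirac approximation is far greater than the level spacing in an exponentially large sample.

Katsnelson and Nazaikinskii~\cite{KN} met a similar obstacle in the Aharonov--Bohm effect for a clean graphene tube, where the spectral flow of the lattice Hamiltonian is zero. They observed that exact conservation of the valley is not needed. If the spectral projections commute with a valley projection up to a small constant in norm, then the signature of a quadratic form assigns a stable invariant, the \emph{partial spectral flow}, to each valley separately.

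In the present paper, we apply this idea to the Hall conductance of a disordered sample and prove the exponential lower bound for graphene with smooth disorder. We show that the commutator condition survives down to exponentially small energy resolution. This permits one to define a \emph{partial index} of one valley in any region where the states are localized. The partial index is a half-integer, and we show that this is incompatible with the symmetry of the distribution of impurities. The signature that we use is that of the spectral localizer of Loring and Schulz-Baldes~\cite{Lor,LSB}. The half-integer contribution of a Dirac cone is familiar from~\cite{Hal,OGM}, and the principle that a symmetry holding only on average can prevent localization comes from the physics literature~\cite{FK,FHEA}.

Let us state the limits of the result. The localization length is understood in terms of the mean square displacement or the decay of the averaged propagator and resolvent. We do not claim that most eigenfunctions are spread over this length, and we prove no upper bound. The case of independent values of the potential at the lattice sites is not covered.

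\section{Reminder: The two valleys of the honeycomb lattice}\label{s2}

Let $\Lambda\subset\mathbb{R}^2$ be the honeycomb lattice with bond length~$1$ and with the origin at the center of a hexagon. The Hamiltonian $H_0$ of clean graphene is the adjacency operator on $\ell^2(\Lambda)$. It anticommutes with the operator $\sigma$ equal to $+1$ on one sublattice and $-1$ on the other. We write $S=\operatorname{sign}H_0$.

Let $a_1,a_2,a_3$ be lattice periods of length $\sqrt3$ with zero sum, and let $[T_a\psi](x)=\psi(x+a)$. The valleys are distinguished by the operator
\begin{equation*}
 \Psi=\frac1{2i}\sum_{j=1}^3(T_{a_j}-T_{-a_j}),
\end{equation*}
which commutes with $H_0$ and~$\sigma$. In the momentum representation, with $\alpha_j=\langle k,a_j\rangle$, one has
\begin{equation*}
 H_0^2=3+2\sum_j\cos\alpha_j,\qquad
 \Psi=\sum_j\sin\alpha_j=-4\prod_j\sin\frac{\alpha_j}2 .
\end{equation*}
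The symbol of $H_0$ vanishes at the Dirac points $K$ and $K'$, where $\Psi=3\sqrt3/2$ and $\Psi=-3\sqrt3/2$, respectively. If $\Psi=0$, then one of the $\alpha_j$, say $\alpha_1$, lies in $2\pi\mathbb{Z}$, and $H_0^2=5+4\cos\alpha_2\ge1$. By compactness, for each $\mu\in(0,1)$ there exists a $\kappa>0$ such that
\begin{equation}\label{barrier}
 \abs{H_0}\ge\mu\quad\text{wherever}\quad\abs{\Psi}\le\kappa .
\end{equation}
Thus, at energies between the van Hove singularities $\pm1$, the valleys are separated by a barrier in the momentum space.

A translation-invariant operator with smooth symbol will be called a \emph{multiplier}. The kernel of a multiplier $B$ decays rapidly, and so the Schur test gives
\begin{equation}\label{schur}
 \norm{[B,h]}\le C_B\operatorname{Lip}h
\end{equation}
for the operator of multiplication by any Lipschitz function~$h$.

Finally, the antiunitary involution $[J\psi](x)=\overline{\psi(-x)}$ satisfies
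\begin{equation}\label{J}
 JH_0J=H_0,\qquad J\Psi J=\Psi,\qquad J\sigma J=-\sigma .
\end{equation}
In particular, it takes each valley to itself.

\section{Main results}

\subsection{The random Hamiltonian}

We study the operator
\begin{equation*}
 H=H_\omega=H_0+V_\omega,\qquad
 V_\omega(x)=\sum_{j\in\mathbb{Z}^2}\omega_j\,u\Bigl(\frac x\xi-j\Bigr),
\end{equation*}
where the $\omega_j\in[-1,1]$ are independent identically distributed random variables. Their distribution is arbitrary. The profile $u$ is real and even on $\mathbb{R}^2$ and holomorphic near the tube $\{z\in\mathbb{C}^2\colon\abs{\Im z}\le b\}$ for some $b\ge1$. We assume that
\begin{equation}\label{u}
\begin{gathered}
 \abs{u(z)}\le M(1+\abs{\Re z})^{-3}\quad\text{in the tube},\\
 \abs{u(x)}\le M_m(1+\abs x)^{-m}\quad\text{for all $m$},\qquad
 \sum_j\abs{u(x-j)}\le v<1,\qquad x\in\mathbb{R}^2 .
\end{gathered}
\end{equation}
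A Gaussian of suitable height is an example, with $b=1$. The amplitude $v$ need not be small.

Positive constants $c$ and $C$ may depend on $v$, $M$, $M_m$ and on the objects fixed in each statement, but they are independent of $\xi$, $b$, and the distribution of~$\omega_j$. We write $G(z)=(H-z)^{-1}$. Since $H$ is real, the kernel $G(x,x';z)$ is symmetric.

\subsection{Lower bounds for the localization length}

Fix a compact interval $I\subset(v-1,1-v)$ of positive length and a smooth function $g\colon\mathbb{R}\to[0,1]$ equal to $1$ near~$I$. Consider the wave packet $\psi_{x,t}=e^{-itH}g(H)\delta_x$ issuing from a site~$x$ and its weight at distance at least $r$ from~$x$,
\begin{equation*}
 W(x,r,t)=\sum_{\abs{x'-x}\ge r}\abs{\psi_{x,t}(x')}^2 .
\end{equation*}

\begin{theorem}\label{th1}
There exist $c,C>0$ such that, for $\xi\ge C$ and for every $r$ with $\xi^2\le r\le e^{cb\xi}$, one has
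\begin{equation}\label{main}
 \EE\,W(x,r,t)\ge\frac{c}{r\log r}
\end{equation}
for some site $x$ and some time $0\le t\le Cr^2\log r$.
\end{theorem}

The proof gives the same bound for the average over all sites $x$ in a disk of radius proportional to~$r$. Thus, up to exponentially large distances, the packet has a power tail, which is formed within the diffusion time (up to a logarithm). Define the localization length $\ell_g\in[0,\infty]$ by
\begin{equation*}
 \ell_g^2=\sup_{x,t}\ \EE\sum_{x'}\abs{x'-x}^2\abs{\psi_{x,t}(x')}^2 .
\end{equation*}

\begin{corollary}\label{cor}
\textup{(a)} If $\xi\ge C$, then $\ell_g\ge e^{cb\xi}$.

\textup{(b)} If $\xi\ge C$ and $\EE\abs{\psi_{x,t}(x')}^2\le Ae^{-\abs{x-x'}/\ell}$ for all $x,x',t$, where $A,\ell\ge2$, then $\ell\log A\ge e^{cb\xi}$.

\textup{(c)} Let $u=\lambda w$, where $w$ is a fixed real even Schwartz function whose Fourier transform is supported in the unit disk, and let $I\subset(-1,1)$. Then $\ell_g\ge\lambda^{-c\xi}$ for all $\xi\ge C$ and $0<\lambda\le1/C$.
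\end{corollary}

\begin{proof}
Take the largest $r$ allowed in Theorem~\ref{th1}. Then $\ell_g^2\ge cr/\log r$, which gives~(a). In~(b), we have $\EE W\le CA\ell^2e^{-r/(2\ell)}$, which contradicts~\eqref{main} if $\ell\log A\le\sqrt r$. In~(c), the Paley--Wiener estimate $\abs{w(z)}\le C(1+\abs z)^{-3}e^{\abs{\Im z}}$ shows that, for small~$\lambda$, conditions~\eqref{u} hold with $b=\log(1/\lambda)$ and with constants independent of~$\lambda$. It remains to apply~(a).
\end{proof}

At a fixed amplitude of the potential, the transport mean free path is expected to be of the order of~$\xi$, so that (a) has the form predicted by the scaling theory. Part~(c) shows that a \emph{fixed} correlation length suffices to exceed any prescribed power of~$1/\lambda$.

Our second theorem deals with a single energy and with the fractional moment criterion of localization~\cite{AM}.

\begin{theorem}\label{th2}
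Fix $E\in(v-1,1-v)$ and $s\in(0,1)$. There exist $c,C>0$ such that if $\xi\ge C$ and
\begin{equation}\label{fm}
 \EE\abs{G(x,x';E+iy)}^s\le Ae^{-\abs{x-x'}/\ell}\qquad\text{for all $x,x'\in\Lambda$ and $y>0$},
\end{equation}
then $\max\{A,\ell\}\ge e^{cb\xi}$.
\end{theorem}

\subsection{Partial index}\label{ss33}

Fix $\mu$ and $\kappa$ as in~\eqref{barrier}. Take a smooth function $\vartheta\colon\mathbb{R}\to[0,\pi/2]$ equal to $0$ on $(-\infty,0]$ and to $\pi/2$ on $[\kappa/2,\infty)$, and introduce the multipliers
\begin{equation*}
 P=\cos\vartheta(-\Psi),\quad Q=\sin\vartheta(-\Psi),\qquad
 P'=\cos\vartheta(\Psi),\quad Q'=\sin\vartheta(\Psi).
\end{equation*}
Here $P$ and $P'$ are smoothed projections onto the valleys $K$ and~$K'$. The product $PP'$ is supported in the barrier $\abs\Psi\le\kappa/2$, and
\begin{equation}\label{PQ}
 QQ'=0,\qquad QP'=Q .
\end{equation}

Let $R$ be a large length, and let $\Omega=\{x\in\Lambda\colon\abs x\le30R\}$. By $\mathcal{F}$ we denote the set of real functions $h$ on $\Lambda$ supported in $\Omega$ and satisfying $\abs h\le1$ and $\operatorname{Lip}h\le1/R$. In the following definition, modeled on that of a tame family in~\cite{KN}, one should think of $F$ as a regularization of $\operatorname{sign}(H-E)$.

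\begin{definition}\label{tame}
A self-adjoint operator $F$ on $\ell^2(\Lambda)$ with $\norm F\le1$ is \emph{$\varepsilon$-tame} if
\begin{enumerate}
\item[(i)] $\norm{[F,h]}\le\varepsilon$ and $\norm{(1-F^2)h}\le\varepsilon$ for all $h\in\mathcal{F}$;
\item[(ii)] $\norm{[F,P]}\le\varepsilon$, $\norm{[F,Q']}\le\varepsilon$, and $\norm{(F-S)PP'}\le\varepsilon$.
\end{enumerate}
\end{definition}

Condition (i) expresses localization in~$\Omega$, and (ii) says that $F$ almost preserves the valleys and is close to $S$ in the barrier.

For $a\in\mathbb{R}^2$ with $\abs a\le20R$, set $X=(X_1,X_2)=(x-a)/R$, and let $\chi_a$ and $\widehat\chi_a$ be the characteristic functions of the disks $\abs X\le5$ and $\abs X\le6$. Let $\tau_j$ be the Pauli matrices. For a self-adjoint operator $A$ on $\ell^2(\Lambda;\mathbb{C}^d)$, consider the spectral localizer
\begin{equation}\label{L}
 L(A,a)=A\otimes\tau_3+X_1\otimes\tau_1+X_2\otimes\tau_2 .
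\end{equation}
We denote by $n(A,a)$ half the signature of its quadratic form on the finite-dimensional range of~$\chi_a$.

\begin{definition}
The \emph{partial index} of $F$ along the valley $K$ is the number
\begin{equation}\label{nu}
 \nu(F,a)=\tfrac12\bigl(n(A_+,a)+n(A_-,a)\bigr),\qquad
 A_\pm=\tfrac12(PF+FP)\pm Q\sigma .
\end{equation}
\end{definition}

In other words, we keep $F$ in the valley $K$, replace it by a mass term in the valley~$K'$, and average over the two signs of the mass.

\begin{theorem}\label{th3}
There exist $\varepsilon_0,R_0>0$ such that the following assertions hold for $R\ge R_0$ and for every $\varepsilon_0$-tame operator~$F$.

\textup{(a)} The number $\nu(F)=\nu(F,a)$ is independent of $a$ and lies in $\mathbb{Z}+\frac12$.

\textup{(b)} The operator $JFJ$ is $\varepsilon_0$-tame, and $\nu(JFJ)=-\nu(F)$.

\textup{(c)} If $F_1$ is $\varepsilon_0$-tame and $\norm{\widehat\chi_a(F-F_1)\widehat\chi_a}\le\varepsilon_0$ for some $a$ with $\abs a\le20R$, then $\nu(F_1)=\nu(F)$.
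\end{theorem}

This theorem is proved in Sec.~\ref{s4}.

\subsection{Proof of Theorems~\ref{th1} and~\ref{th2}}\label{ss34}

Three estimates are stated here as lemmas and proved in the Appendix.

\paragraph{A.} Fix $e_0<1-v$ such that the energies in question lie in $[-e_0,e_0]$, and take $\mu\in(e_0+v,1)$ in Sec.~\ref{ss33}. For $\abs E\le e_0$ and $\eta>0$, set
\begin{equation}\label{F}
 f_\eta(\lambda)=\frac2\pi\arctan\frac\lambda\eta,\qquad
 F=F_\omega=f_\eta(H-E)=\frac2\pi\int_\eta^\infty\Re G(E+iy)\,dy,
\end{equation}
where $\Re G=(G+G^*)/2$. Condition~(ii) of Definition~\ref{tame} holds for all configurations of impurities, even when $\eta$ is exponentially small.

\begin{lemma}[proved in Sec.~\ref{A1}]\label{l1}
There exist $c_0,C>0$ such that
\begin{equation*}
 \norm{[F,P]}+\norm{[F,Q']}+\norm{(F-S)PP'}\le C\xi^{-1/2}
\end{equation*}
for all $\omega$, $\xi\ge1$, $\abs E\le e_0$, and $e^{-c_0b\xi}\le\eta\le\xi^{-1/2}$.
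\end{lemma}

\paragraph{B.} Fix an exponent $q\ge2$. Let $\varepsilon\in(0,\frac12)$ be a number to be chosen in~\textbf{C}; until then, the constants are independent of~$\varepsilon$. Assume that
\begin{equation}\label{range}
 \xi\ge\varepsilon^{-2},\qquad R\ge\xi^2,\qquad
 \max\{R^{-q},e^{-c_0b\xi}\}\le\eta\le R^{-1}.
\end{equation}
Set $y_1=(\varepsilon R)^{-1}$ and define nonnegative random variables by
\begin{gather*}
 N(y)^2=\sum_{x\in\Omega}\ \sum_{\abs{x'-x}\ge\varepsilon R}\abs{G(x,x';E+iy)}^2,\\
 Y=\eta\sum_{x\in\Omega}\Im G(x,x;E+i\eta),\qquad
 Z=\frac1R\int_\eta^{y_1}N(y)^2\,dy .
\end{gather*}
Here $Y$ measures the number of states in $\Omega$ with energy within $\eta$ of~$E$, and $Z$ measures propagation over the distance~$\varepsilon R$. A configuration $\omega$ is said to be \emph{insulating} if $Y+Z\le\varepsilon^3$.

\begin{lemma}[proved in Sec.~\ref{A2}]\label{l2}
If $\omega$ is insulating, then $\norm{[F,h]}+\norm{(1-F^2)h}\le C\varepsilon$ for all $h\in\mathcal{F}$.
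\end{lemma}

\begin{lemma}[proved in Sec.~\ref{A3}]\label{l3}
Let $\abs a\le20R$. If $\omega$ and $\omega'$ are insulating and $\omega_j=\omega'_j$ whenever $\abs{\xi j-a}<10R$, then $\norm{\widehat\chi_a(F_\omega-F_{\omega'})\widehat\chi_a}\le C\varepsilon$.
\end{lemma}

\paragraph{C.} We fix $\varepsilon$ so small that the right-hand sides in these three lemmas do not exceed $\varepsilon_0$ and that \eqref{range} implies $R\ge R_0$. Then $F_\omega$ is $\varepsilon_0$-tame for each insulating~$\omega$.

Given $\omega$, let us rotate through $\pi$ either all impurities or only those in a disk:
\begin{equation*}
 \check\omega_j=\omega_{-j},\qquad
 \widehat\omega_j=\begin{cases}\omega_{-j},&\abs{\xi j}<10R,\\ \omega_j,&\abs{\xi j}\ge10R.\end{cases}
\end{equation*}
We claim that \emph{$\omega$ and $\widehat\omega$ cannot both be insulating}. Assume the contrary. Since $u$ is even, $V_{\check\omega}(x)=V_\omega(-x)$. Hence $\check\omega$ is insulating as well, and $F_{\check\omega}=JF_\omega J$. We apply Lemma~\ref{l3} and Theorem~\ref{th3},\,(c) twice, first to $\omega$ and $\widehat\omega$ with $\abs a=20R$ and then to $\widehat\omega$ and $\check\omega$ with $a=0$. Together with Theorem~\ref{th3},\,(b), this gives
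\begin{equation*}
 \nu(F_\omega)=\nu(F_{\widehat\omega})=\nu(F_{\check\omega})=-\nu(F_\omega),
\end{equation*}
which is impossible for an element of $\mathbb{Z}+\frac12$.

\paragraph{D.} The configurations $\omega$ and $\widehat\omega$ have the same distribution. Therefore, $\omega$ is insulating with probability at most $\frac12$, and
\begin{equation}\label{key}
 \EE(Y+Z)\ge\varepsilon^3/2
\end{equation}
for every $E\in[-e_0,e_0]$ under conditions~\eqref{range}. Both theorems follow from this inequality.

\paragraph{E.} To prove Theorem~\ref{th1}, take $q=3$, $R=r/\varepsilon$, and $\eta=c_1R^{-2}$. By the spectral theorem, $\int_{\mathbb{R}}Y\,dE=\pi\eta\abs\Omega$, where $\abs\Omega\le CR^2$ is the number of sites in~$\Omega$. We fix $c_1\in(0,1)$ so that this integral is at most $\varepsilon^3\abs I/4$. Conditions~\eqref{range} hold for large $\xi$ and $\xi^2\le r\le e^{c_0b\xi/3}$, and \eqref{key} gives
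\begin{equation*}
 \int_\eta^{y_1}\Bigl(y\int_I\EE N(y)^2\,dE\Bigr)\frac{dy}y\ge\frac{\varepsilon^3\abs I}4R .
\end{equation*}
Let $\chi_{x,r}$ be the characteristic function of the set $\{x'\colon\abs{x'-x}\ge r\}$. Since $\log(y_1/\eta)\le C\log r$, there exists a $y\in[\eta,y_1]$ such that
\begin{equation}\label{res}
 \frac1{\abs\Omega}\sum_{x\in\Omega}\frac y\pi\int_I\EE\norm{\chi_{x,r}G(E+iy)\delta_x}^2\,dE\ge\frac c{r\log r}.
\end{equation}

\paragraph{F.} The function $(1-g(\lambda))/(\lambda-E-iy)$ has bounded derivatives on $[-4,4]$ uniformly in $E\in I$ and $0<y\le1$. By Jackson's theorem, it can be approximated there within $C/r$ by a polynomial of degree less than~$r$. Such a polynomial in $H$ has no matrix entries at distance $\ge r$, and so
\begin{equation*}
 \norm{\chi_{x,r}G(E+iy)(1-g(H))\delta_x}\le C/r .
\end{equation*}
Thus, \eqref{res} remains valid, with a smaller~$c$, if $\delta_x$ is replaced by $g(H)\delta_x$. Now we extend the integration to all $E\in\mathbb{R}$ and use the Plancherel formula
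\begin{equation*}
 \frac y\pi\int_{\mathbb{R}}\norm{\chi_{x,r}G(E+iy)g(H)\delta_x}^2\,dE
 =2y\int_0^\infty e^{-2yt}\,W(x,r,t)\,dt .
\end{equation*}
The times $t>y^{-1}\log r$ contribute at most $r^{-2}$. Hence the average of $\EE W(x,r,t)$ over $x\in\Omega$ is at least $c/(r\log r)$ for some $t\le\eta^{-1}\log r\le Cr^2\log r$. This proves Theorem~\ref{th1}.

\paragraph{G.} To prove Theorem~\ref{th2}, take $q=4/s$, $\eta=e^{-c_0b\xi}$, and $R=\eta^{-1/q}$. Conditions~\eqref{range} hold for large~$\xi$. Suppose that \eqref{fm} is true with $A,\ell\le\sqrt R$. For $y\ge\eta$, each entry of $G(E+iy)$ satisfies $\abs G\le1/\eta$, whence $\eta\abs G\le\eta^s\abs G^s$ and $\abs G^2\le\eta^{-2}\abs G^s$. It follows that
\begin{equation*}
 \EE Y\le\abs\Omega\eta^sA\le CR^{-3/2},\qquad
 \EE Z\le CR^{2q+2}e^{-\varepsilon\sqrt R/2}.
\end{equation*}
This contradicts~\eqref{key} for large~$\xi$. Thus, $\max\{A,\ell\}>\sqrt R=e^{c_0sb\xi/8}$. \qed

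\section{Partial index: Details}\label{s4}

We first study the signature $n(A,a)$ for a general class of operators and then apply the results to the operators~$A_\pm$. In this section, $B_1\approx B_2$ means that $\norm{B_1-B_2}\le C\varepsilon$, where $C$ depends only on the multipliers fixed in Sec.~\ref{ss33}.

\subsection{Local involutions}

\begin{definition}
A self-adjoint operator $A$ on $\ell^2(\Lambda;\mathbb{C}^d)$ with $\norm A\le2$ is a \emph{local $\varepsilon$-involution} if $\norm{[A,h]}\le\varepsilon$ and $\norm{(1-A^2)h}\le\varepsilon$ for all $h\in\mathcal{F}$.
\end{definition}

\begin{lemma}\label{l4}
For sufficiently small $\varepsilon$, local $\varepsilon$-involutions have the following properties.

\textup{(a)} The number $n(A)=n(A,a)$ is an integer independent of~$a$, and $n(A\oplus A_1)=n(A)+n(A_1)$.

\textup{(b)} If $\norm{\chi_a(A-A_1)\chi_a}<\frac12$ for some $a$, then $n(A)=n(A_1)$. In particular, $n$ is constant along norm continuous paths of local $\varepsilon$-involutions.

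\textup{(c)} $n(JAJ)=-n(A)$.
\end{lemma}

\begin{proof}
Let $m$ be a function supported in $\Omega$ such that $\chi_a\le m\le1$, and let $L_m$ be the operator $L(mAm,a)$ on functions supported in~$\Omega$. We claim that
\begin{equation}\label{gap}
 \norm{L_m\psi}\ge\tfrac12\norm\psi .
\end{equation}
Take fixed smooth real functions $\varphi_0,\varphi_1,\varphi_2$ of $X$ such that $\varphi_1^2+\varphi_2^2=1$, $\varphi_2=0$ for $\abs X\le3$, $\varphi_2=1$ for $\abs X\ge4$, $\varphi_0=1$ for $\abs X\le4$, and $\varphi_0=0$ for $\abs X\ge5$. Then $\varphi_1$, $1-\varphi_2$, and $X_j\varphi_0$ are bounded multiples of elements of~$\mathcal{F}$. In particular, $[L_m,\varphi_j]\approx0$ for $j=1,2$, and
\begin{equation}\label{ims}
 \norm{L_m\psi}\ge\bigl(\norm{L_m\varphi_1\psi}^2+\norm{L_m\varphi_2\psi}^2\bigr)^{1/2}-C\varepsilon\norm\psi .
\end{equation}
Since $\norm A\le2$ and $\abs X\ge3$ on the support of $\varphi_2$, we have $\norm{L_m\varphi_2\psi}\ge\norm{\varphi_2\psi}$. Next,
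\begin{equation*}
 \varphi_1L_m^2\varphi_1=\varphi_1(mAm)^2\varphi_1+\abs X^2\varphi_1^2
 +\sum_{j=1}^2\varphi_1[A,X_j\varphi_0]\varphi_1\otimes\tau_3\tau_j .
\end{equation*}
The last sum is $\approx0$. Further, $mAm\varphi_1=mA\varphi_1\approx\varphi_1A\approx A\varphi_1$, so that the first term is $\approx\varphi_1A^2\varphi_1\approx\varphi_1^2$. Hence $\norm{L_m\varphi_1\psi}^2\ge\norm{\varphi_1\psi}^2-C\varepsilon\norm\psi^2$, and \eqref{ims} implies~\eqref{gap}.

For $m=\chi_a$, the matrix $L_m$ is the direct sum of the matrix defining $n(A,a)$ and of the blocks $X_1\tau_1+X_2\tau_2$ at the remaining sites, which have zero signature. The former matrix has even size and no eigenvalues in $(-\frac12,\frac12)$. Thus, $n(A,a)$ is an integer and is unchanged by perturbations of $\chi_aA\chi_a$ of norm less than~$\frac12$. By~\eqref{gap}, the signature of $L_m$ is preserved if we deform $m$ linearly into the characteristic function of $\Omega$ and then move the point~$a$. Additivity is obvious, and (a) and~(b) follow.

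To prove (c), take $a=0$. Conjugation by $J$ combined with complex conjugation in $\mathbb{C}^2$ preserves $\chi_0$ and takes $L(A,0)$ to $JAJ\otimes\tau_3-X_1\otimes\tau_1+X_2\otimes\tau_2$. A further conjugation by $\tau_1$ gives $-L(JAJ,0)$.
\end{proof}

For translation-invariant operators, the signature is known.

\begin{proposition}[special case of \cite{LSB} and \cite{BES}]\label{p1}
Let $A$ be a self-adjoint multiplier with $A^2=1$. For all sufficiently large~$R$, the number $n(A,0)$ is equal, up to a universal sign, to the Chern number of the projection $p=(1-A)/2$.
\end{proposition}

Indeed, let $D$ be the operator of multiplication by $x_1+ix_2$. For an involution~$A$, the main theorem of~\cite{LSB} says the following. If $12\varkappa\norm{[D,A]}\le1$ and $\rho>2/\varkappa$, then half the signature of $A\otimes\tau_3+\varkappa(x_1\otimes\tau_1+x_2\otimes\tau_2)$ on the disk $\abs x\le\rho$ is, up to the sign convention, the Fredholm index of $pD\abs D^{-1}p$ on the range of~$p$. This index is the Chern number~\cite{BES}. In our case, $\varkappa=1/R$ and $\rho=5R$.

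\subsection{Proof of Theorem~\ref{th3}}

Let $F$ be $\varepsilon$-tame, where $\varepsilon$ is small, and let $R\ge1/\varepsilon$. By~\eqref{schur}, all multipliers used below satisfy $[B,h]\approx0$ for $h\in\mathcal{F}$.

First, let us check that the $A_\pm$ are local $C\varepsilon$-involutions. Clearly, $\norm{A_\pm}\le2$ and $[A_\pm,h]\approx0$. Further,
\begin{equation*}
 A_\pm^2\approx(PF\pm\sigma Q)(FP\pm Q\sigma)=PF^2P+Q^2\pm(PFQ\sigma+\sigma QFP).
\end{equation*}
By \eqref{PQ} and condition~(ii), $PFQ\approx FPP'Q\approx SPQ$. Since $S\sigma=-\sigma S$, the last parenthesis is $\approx0$. Hence $(1-A_\pm^2)h\approx P(1-F^2)hP\approx0$, and Lemma~\ref{l4} applies.

\medskip

(a) The independence of $a$ follows from Lemma~\ref{l4}. It remains to show that $n(A_+)-n(A_-)$ is odd. We compare $F$ with the involution
\begin{equation*}
 F^0=S\cos\vartheta\bigl(\abs\Psi-\tfrac\kappa2\bigr)+\sigma\sin\vartheta\bigl(\abs\Psi-\tfrac\kappa2\bigr),
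\end{equation*}
which is a multiplier by~\eqref{barrier} and coincides with $S$ for $\abs\Psi\le\kappa/2$. The operators $A^0_\pm=PF^0\pm Q\sigma$ are multipliers and exact involutions. They have the form $\alpha S+\beta_\pm\sigma$, where the scalar symbols satisfy $\alpha\ge0$, $\beta_+\ge0$, and $\beta_-\Psi\ge0$. Consequently, the segments joining $A^0_+$ with $\sigma$ and $A^0_-$ with $H_0+\Psi\sigma$ consist of invertible multipliers.

The Chern number for $\sigma$ is zero. The operator $H_0+\Psi\sigma$ is the Haldane Hamiltonian~\cite{Hal}, whose Chern number is $\pm1$: its normalized symbol, viewed as a mapping into the sphere, takes the value $\sigma$ only at the point~$K$, and this point is nondegenerate. By Proposition~\ref{p1},
\begin{equation}\label{clean}
 n(A^0_+)-n(A^0_-)=\pm1 .
\end{equation}

Now we take two copies of the lattice and interchange their valleys~$K$. Set
\begin{equation*}
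 \Delta=A_+-A^0_+=A_--A^0_-\approx(F-F^0)P,\qquad
 U_t=\begin{pmatrix}\cos t\vartheta(\Psi)&-\sin t\vartheta(\Psi)\\ \sin t\vartheta(\Psi)&\cos t\vartheta(\Psi)\end{pmatrix}.
\end{equation*}
The operators $U_t(A_+\oplus A^0_-)U_t^*$, $t\in[0,1]$, form a path of local $C\varepsilon$-involutions. To find its endpoint, write
\begin{equation*}
 A_+\oplus A^0_-=(A^0_-\oplus A^0_-)+(2Q\sigma\oplus0)+(\Delta\oplus0).
\end{equation*}
The first term commutes with $U_1$, and so does the second by~\eqref{PQ}. For the third term, we have $\Delta P'\approx(F-S)PP'\approx0$ and $Q'\Delta Q'\approx\Delta(1-P'^2)\approx\Delta$. Hence
\begin{equation*}
 U_1(\Delta\oplus0)U_1^*=\begin{pmatrix}P'\Delta P'&P'\Delta Q'\\ Q'\Delta P'&Q'\Delta Q'\end{pmatrix}\approx0\oplus\Delta ,
\end{equation*}
and the endpoint is $\approx A^0_+\oplus A_-$. By Lemma~\ref{l4},
\begin{equation*}
 n(A_+)+n(A^0_-)=n(A^0_+)+n(A_-),
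\end{equation*}
and \eqref{clean} shows that $n(A_+)-n(A_-)=\pm1$.

\medskip

(b) The operator $J$ preserves the set $\mathcal{F}$ and commutes with $S$, $P$, $Q$, $P'$, and~$Q'$; hence $JFJ$ is $\varepsilon$-tame. By~\eqref{J}, the operators assigned to it in~\eqref{nu} are $JA_\mp J$. It remains to use Lemma~\ref{l4},\,(c).

\medskip

(c) Take $h\in\mathcal{F}$ with $\chi_a\le h\le\widehat\chi_a$. Then $\chi_aP=\chi_ahP\approx\chi_aPh$, and so $\chi_aP(F-F_1)\chi_a\approx0$. The same is true of the adjoint operator, and Lemma~\ref{l4},\,(b) applies to both terms in~\eqref{nu}. \qed

\section{Conclusions}

A real Hamiltonian on the honeycomb lattice has no Hall conductance to protect its states from localization. Nevertheless, an invariant attached to an approximately conserved quantum number restricts localization for as long as the conservation law can be trusted. Since the invariant is a signature, the law need only hold up to a small constant in norm. For a smooth potential, the valley changes by tunneling in the momentum space, and so the restriction persists for exponentially long times. No expansion in the disorder is involved, and the only property of the randomness used is that the impurities in a disk can be rotated through $\pi$ without changing their distribution.

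Two natural questions remain unanswered here. One is whether the fraction $1/(r\log r)$ in Theorem~\ref{th1} can be replaced by a constant, as true diffusion would require. The other is whether an exponential bound holds for short-range disorder, which mixes the valleys already in the first order.

\appendix
\section{Some resolvent estimates}

The integral representation in~\eqref{F} and the resolvent identity imply that
\begin{equation}\label{inter}
 \norm{f_y(K_1)B-Bf_y(K_2)}\le y^{-1}\norm{K_1B-BK_2}
\end{equation}
for any bounded self-adjoint $K_1,K_2$ and bounded~$B$.

\subsection{Proof of Lemma~\ref{l1}}\label{A1}

By~\eqref{u}, the potential $V$ is holomorphic and bounded by $CM$ for $\abs{\Im z}\le b\xi$. In particular, $\operatorname{Lip}V\le C/\xi$. By the Cauchy estimates on a polydisk with radii $b\xi/(\sqrt3n)$, every $n$th finite difference of $V$ with steps $\pm a_j$ is bounded by $CM(\sqrt3n/(b\xi))^n$. Since
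\begin{equation*}
 [T_a,VT_{a'}]=(V(\cdot+a)-V)T_{a+a'},
\end{equation*}
the $n$-fold commutator of $\Psi$ with $V$ is a sum of $6^n$ such differences multiplied by shifts and by coefficients of modulus~$2^{-n}$. Using $n^n\le e^nn!$, we obtain
\begin{equation*}
 \norm{e^{\theta\Psi}Ve^{-\theta\Psi}-V}\le CM\sum_{n\ge1}\Bigl(\frac{15\abs\theta}{b\xi}\Bigr)^n\le\frac\gamma2,
 \qquad\gamma=\mu-e_0-v>0,
\end{equation*}
for real $\theta$ with $\abs\theta\le c_2b\xi$, where $c_2>0$ is a sufficiently small constant.

Now we use the Combes--Thomas argument~\cite{CT} in the momentum space. Let $\Pi_\pm$ and $B_\pm$ be the spectral projections corresponding to $\pm\Psi>\kappa$ and $\pm\Psi>\kappa/2$, respectively, and let $B_0=1-B_+-B_-$. We open a gap in one valley or in both,
\begin{equation*}
 H^\sharp=H+\sigma\Pi_-,\qquad \widetilde H=H+\sigma(\Pi_++\Pi_-),
\end{equation*}
and denote the resolvents of $H$, $H^\sharp$, and $\widetilde H$ at $z=E\pm iy$, $0<y\le1$, by $G$, $G^\sharp$, and~$\widetilde G$. The operator $\widetilde H-V$ commutes with~$\Psi$, and its square is $H_0^2+\Pi_++\Pi_-\ge\mu^2$ by~\eqref{barrier}. Therefore, $\norm{e^{\theta\Psi}\widetilde Ge^{-\theta\Psi}}\le2/\gamma$ for $\abs\theta\le c_2b\xi$. It follows that the block of $\widetilde G$ between any two spectral intervals of $\Psi$ at distance $\ge\kappa/2$ has norm at most $C\varrho$, where
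\begin{equation*}
 \varrho=e^{-2c_0b\xi},\qquad c_0=c_2\kappa/4 .
\end{equation*}
We have the resolvent identities
\begin{equation*}
 G=\widetilde G+\widetilde G(\Pi_++\Pi_-)\sigma G,\qquad
 G^\sharp=\widetilde G+\widetilde G\Pi_+\sigma G^\sharp,\qquad
 G=G^\sharp+G\sigma\Pi_-G^\sharp .
\end{equation*}
Since $\Pi_-=\Pi_-B_-$, they successively give
\begin{equation*}
 \norm{B_0G}\le C+\frac{C\varrho}y,\qquad
 \norm{B_-G^\sharp B_+}\le\frac{C\varrho}y,\qquad
 \norm{B_-GB_+}\le\frac{C\varrho}{y^2}.
\end{equation*}
By passing to adjoints, we obtain the same bounds for $GB_0$ and $B_+GB_-$. Each of $P$ and $Q'$ is constant on the range of $B_+$ and on that of~$B_-$, while $PP'=B_0PP'$. Thus,
\begin{equation*}
 \norm{[G,P]}+\norm{[G,Q']}+\norm{GPP'}\le C(1+\varrho y^{-2}).
\end{equation*}

Set $y_0=\xi^{-1/2}$ and $F_0=f_{y_0}(H-E)$. By integrating the last inequality over $[\eta,y_0]$, we see that replacing $F$ by $F_0$ changes the norms in the lemma by at most $C(y_0+\varrho/\eta)\le C\xi^{-1/2}$. It remains to prove the lemma for~$F_0$. By \eqref{inter} and~\eqref{schur},
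\begin{equation*}
 \norm{[F_0,P]}\le y_0^{-1}\norm{[V,P]}\le C\xi^{-1/2},
\end{equation*}
and likewise for~$Q'$. Finally, consider the multipliers $D_\pm=\frac12(1\pm S)PP'$ and the operators
\begin{equation*}
 K_\pm=\pm\max\{\pm H_0,\mu\}+V-E .
\end{equation*}
One has $\pm K_\pm\ge\gamma$, and hence $f_{y_0}(K_\pm)=\pm1+O(y_0)$. By~\eqref{barrier},
\begin{equation*}
 (H-E)D_\pm-D_\pm K_\pm=[V,D_\pm]=O(1/\xi).
\end{equation*}
Now \eqref{inter} gives $F_0D_\pm=\pm D_\pm+O(\xi^{-1/2})$. Adding these two relations, we obtain $F_0PP'=SPP'+O(\xi^{-1/2})$. \qed

\subsection{Proof of Lemma~\ref{l2}}\label{A2}

The elementary inequality $(1-f_\eta(\lambda)^2)^2\le4\eta^2/(\lambda^2+\eta^2)$ shows that the Hilbert--Schmidt norm of $(1-F^2)h$ is at most $2\sqrt Y\le2\varepsilon$.

To estimate the commutator, write $F=f_{y_1}(H-E)+B$, where
\begin{equation*}
 B=\frac2\pi\int_\eta^{y_1}\Re G(E+iy)\,dy,\qquad\norm B\le1 .
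\end{equation*}
By \eqref{inter} and \eqref{schur}, the commutator of the first term with $h$ has norm at most $C/(Ry_1)=C\varepsilon$. Tile the plane by squares of side $\varepsilon R$, and let $B_{\mathrm{near}}$ consist of the blocks of $B$ between coinciding or touching squares. The function $h$ varies by at most $C\varepsilon$ on each such pair of squares, and so each block of $[B_{\mathrm{near}},h]$ has norm at most $C\varepsilon$. There are at most nine blocks in each row and column, whence $\norm{[B_{\mathrm{near}},h]}\le C\varepsilon$.

The self-adjoint operator $B_{\mathrm{far}}=B-B_{\mathrm{near}}$ has entries only at distances $\ge\varepsilon R$. Therefore,
\begin{equation*}
 \norm{hB_{\mathrm{far}}}\le\int_\eta^{y_1}N(y)\,dy\le(y_1RZ)^{1/2}\le\varepsilon ,
\end{equation*}
and $\norm{[B_{\mathrm{far}},h]}\le2\varepsilon$. \qed

\subsection{Proof of Lemma~\ref{l3}}\label{A3}

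In this proof, primes mark the objects associated with~$\omega'$. Take a function $0\le\varphi\le1$ with $\operatorname{Lip}\varphi\le1/R$ equal to $1$ for $\abs{x-a}\le7R$ and to $0$ for $\abs{x-a}\ge8R$. The impurities at which the two configurations differ lie at distance at least $2R$ from its support. Since $R/\xi\ge\sqrt R$, it follows from~\eqref{u} that
\begin{equation*}
 \norm{\varphi(V'-V)}\le CR^{-q-1}\le C\eta/R .
\end{equation*}
At the point $E+iy$, we have
\begin{equation*}
 \widehat\chi_a(G-G')\widehat\chi_a=\widehat\chi_a(G\varphi-\varphi G')\widehat\chi_a
 =\widehat\chi_aG\bigl([\varphi,H_0]+\varphi(V'-V)\bigr)G'\widehat\chi_a .
\end{equation*}
The norm of this operator is at most $C/(Ry^2)$, and so the integral over $y\ge y_1$ is at most~$C\varepsilon$.

For $y\le y_1$, note that $\widehat\chi_a$ is supported in $\Omega$ and that $[\varphi,H_0]$ only involves sites at distance $\ge R-1\ge\varepsilon R$ from the support of~$\widehat\chi_a$. Estimating the two resolvents by their Hilbert--Schmidt norms and using the symmetry of the kernels, we obtain
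\begin{equation*}
 \norm{\widehat\chi_a(G-G')\widehat\chi_a}\le\frac CRN(y)N'(y)+\frac{C\eta}{Ry^2}.
\end{equation*}
The integral of the right-hand side over $[\eta,y_1]$ does not exceed $C\sqrt{ZZ'}+C/R\le C\varepsilon$. The lemma now follows from~\eqref{F}. \qed

\end{document}
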